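\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,bbm,hyperref}

\newtheorem{prop}{Proposition}
\newtheorem{corr}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tunit}{\mathbbm{1}}
\newcommand{\ul}{\underline}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\fet}{\text{f\'et}}
\newcommand{\et}{\text{\'et}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator*{\colim}{colim}

\title{Finite Étale Transfers and Units of Normed Motivic Spectra}
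\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Over a field of characteristic zero, we show that the space of units of every
normed motivic spectrum is an infinite $\PP^1$-loop space whose transfers are
the norms. Over a perfect field of characteristic $p$ this holds after
inverting $p$, and it fails integrally. The main step is a recognition
principle for effective motivic spectra that uses only finite étale transfers.
We also deloop the sheaf $\ul{GW}^\times$ in characteristic $2$.
\end{abstract}

\tableofcontents

\section{Introduction}

This article studies the space of units $GL_1(E)\subset\Omega^\infty E$ of a
motivic ring spectrum $E$ over a perfect field $k$, and its sheaf of components
$\ul\pi_0(E)^\times$. If $E$ is \emph{normed} in the sense of Bachmann--Hoyois
\cite{BH}, then $GL_1(E)$ has multiplicative transfers along finite étale maps.
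Bachmann \cite{B1} raised the question whether it is an infinite $\PP^1$-loop
space. His main theorem confirms a first consequence of this for the sphere: if
$char(k)\ne2$, then $\ul{GW}^\times$ is the zeroth sheaf of a homotopy module
whose transfers are Rost's norms.

We answer the question as follows. Let $e$ be the exponential characteristic of
$k$, so that $e=1$ in characteristic zero.
\begin{enumerate}[(A)]
\item After inverting $e$, motivic $S^1$-spectra with finite étale transfers
 are equivalent to effective motivic $\PP^1$-spectra (Theorem \ref{thm:rec}).
\item For every normed spectrum $E$ there is a very effective spectrum
 $gl_1(E)$ with $\Omega^\infty gl_1(E)\simeq GL_1(E)[1/e]$, whose finite étale
 transfers are the norms of $E$ (Theorem \ref{thm:final}).
\item For every $k$ of positive characteristic there is a normed $E$ such that
 $GL_1(E)$, with its multiplication, is not an infinite $\PP^1$-loop space.
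 So $e$ must be inverted in both (A) and (B) (Theorem \ref{thm:counter}).
\end{enumerate}
For the sphere, passing to $\ul\pi_0$ in (B) gives back Bachmann's delooping of
$\ul{GW}^\times$. We also remove his hypothesis $char(k)\neq2$ (Corollary
\ref{corr:GW}).

\paragraph{Organisation.}
Section \ref{sec:fet} introduces sheaves with finite étale transfers and shows
that they are insensitive to Frobenius once $e$ is inverted. Section
\ref{sec:G} describes their $\PP^1$-stabilisation by a variant $G_n$ of framed
correspondences. In Section \ref{sec:mult} we filter $G_n$ by multiplicity and
prove three properties of it, from which (A) follows formally in Section
\ref{sec:canc}. Section \ref{sec:units} shows that $\ul\pi_0(E)^\times$ is
strictly homotopy invariant, with no prime inverted. We deduce (B) in Section
\ref{sec:deloop} and prove (C) in Section \ref{sec:counter}. Appendix
\ref{sec:app} states the main results that we quote, labelled (R1)--(R4).

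\paragraph{Notations and conventions.}
The field $k$ is perfect. Sheaves and cohomology are for the Nisnevich topology
on smooth $k$-schemes, and are extended to essentially smooth schemes by
colimits. A \emph{stalk} is the value on an essentially smooth henselian local
scheme. We put $\PP=(\PP^1,\infty)$ and $T^n=\A^n/(\A^n\setminus0)$. The
collapse map $\PP^{\wedge n}\to T^n$ is a motivic equivalence.

\paragraph{Earlier work.}
The known recognition principle for infinite $\PP^1$-loop spaces, due to
Voevodsky, Garkusha--Panin \cite{GP} and
Elmanto--Hoyois--Khan--Sosnilo--Yakerson \cite{EHKSY}, requires transfers along
framed finite syntomic maps. A normed structure does not provide these.
Bachmann \cite{B2} showed that adding finite étale transfers has no effect
\emph{after} $T$ is inverted. We use both results. What (A) adds is a
cancellation theorem for finite étale correspondences. The closest effective
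statement known to us is the comparison of rational étale motives with and
without transfers by Ayoub \cite[Annexe B]{Ay} and Vezzani \cite{Ve}. Strict
homotopy invariance of $\ul{GW}^\times$ in characteristic $\ne2$ is due to
Wendt \cite{We} and Bachmann \cite{B1}.

\paragraph{The scanning argument.}
Over a henselian local base, a finite scheme is uniquely a finite étale
transfer of a scheme whose closed fibre is geometrically a single point. So, as
far as étale transfers are concerned, framed correspondences are built freely
from germs of maps $(\A^n,0)\to(\A^n,0)$ with an isolated zero. Taken over all
multiplicities, these germs form a contractible space. This is an algebraic
form of Segal's scanning argument \cite{Se}, and the contractibility is a form
of Tougeron's theorem that generic germs are finitely determined. The argument
shows that the obstruction to cancellation is a colimit of objects killed by
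powers of $T$. We show that the obstruction is also infinitely divisible by
$T$ and idempotent up to a shift, so it vanishes.

\paragraph{Remark on characteristic $p$.}
The example in (C) is a free normed spectrum. We do not decide whether the
units of the sphere itself deloop integrally in characteristic $p$, except on
$\ul\pi_0$.

\section{Sheaves with finite étale transfers}\label{sec:fet}

\subsection{Free objects}

Let $Cor$ be the $(2,1)$-category of smooth $k$-schemes and spans
$S\leftarrow S'\to Y$ with $S'\to S$ finite étale. A \emph{sheaf with
transfers} is a presheaf on $Cor$ that restricts to a sheaf on smooth schemes.
Write $\cS$ for the $\infty$-category of sheaves of spaces with transfers.
Write $\SH^{S^1,\fet}(k)$ for that of $\A^1$-invariant sheaves of spectra with
transfers, and put $\cC=\SH^{S^1,\fet}(k)[1/e]$. Using (R2), we have symmetric
monoidal left adjoints
\[ Shv_*\xrightarrow{\ h\ }\cS\xrightarrow{\ \lambda\ }\cC
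 \xrightarrow{\ \sigma\ }\cC[T^{-1}]\simeq\SH(k)[1/e]. \]
We put $F=\lambda h$, and abbreviate $F(A)\otimes M$ to $A\otimes M$.

The following facts are standard; see \cite{B2} and compare
\cite[\S3.2]{EHKSY}. For a sheaf of sets $X$, the space $h(X_+)(S)$ is the
groupoid of finite étale $S'\to S$ with an element of $X(S')$. The stalks form
a conservative family of colimit-preserving functors from $\cS$ to
$E_\infty$-monoids. The forgetful functor $\cC\to\SH^{S^1}(k)$ is conservative
and preserves colimits. It sends $\lambda A$ to the motivic localisation of the
spectrum obtained by group completing $A$, with $e$ inverted. The objects
$F(Y_+)$, for $Y$ smooth, are compact generators of $\cC$. Hence the monad of
$\sigma$ is the colimit-preserving functor
\[ Q(M)=\colim_n\Omega^n_\PP(T^n\otimes M). \]

Let $Z\to B$ be unramified. A \emph{germ along $Z$} of a map to $X$ is a
section over $Z$ of the inverse image of the sheaf $X|_{B_{Nis}}$. Locally this
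is a map $U\to X$, where $U$ is an étale $B$-scheme containing $Z$ as a closed
subscheme, up to shrinking $U$. A germ $\phi$ of a map to $\A^n$ \emph{cuts
out} $Z$ if locally $Z=\phi^{-1}(0)$ as schemes. Voevodsky's lemma
\cite[\S3]{GP} has the following version with transfers.

\begin{lemm}\label{lemm:germs}
Let $X$ be a sheaf of sets with a map $\epsilon:X\to\A^n$, and put
$X^\circ=\epsilon^{-1}(\A^n\setminus0)$. Then $h(X/X^\circ)(B)$ is the groupoid
of pairs $(Z,\psi)$, where $Z\to B$ is finite unramified and $\psi$ is a germ
along $Z$ of a map to $X$ such that $\epsilon\psi$ cuts out $Z$. The subsheaf
$X/X^\circ$ consists of the pairs for which $Z\to B$ is a closed immersion.
\end{lemm}
\begin{proof}
These groupoids form an object $\mathcal G$ of $\cS$: pairs glue, and the
transfer along $B'\to B$ regards $Z$ as a $B$-scheme. Taking zero schemes gives
a map $h(X_+)\to\mathcal G$ which is trivial on $h(X^\circ_+)$.

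Let $B$ be henselian local. Each component of $Z$ is closed in a unique
connected finite étale $B$-scheme $B'$, and a germ along it is an element of
$X(B')$. So $\mathcal G(B)$ is the free $E_\infty$-monoid on the groupoid of
pairs $(B',\psi)$ with $B'$ connected and
$\psi\in X(B')\setminus X^\circ(B')$. This is the stalk of the cofibre of
$h(X^\circ_+)\to h(X_+)$. The last claim is the case $B'=B$.
\end{proof}

\subsection{Frobenius}

Suppose $e=p>1$. Let $S^{1/p}\to S$ be the absolute Frobenius, with the
$k$-structure on the source that makes it $k$-linear. Since $k$ is perfect,
$S\mapsto S^{1/p}$ is an autoequivalence of smooth schemes and of $Cor$.
Frobenius is a natural transformation on $Cor$, because it is cartesian on
étale maps. For a sheaf $A$ put $A^\flat(S)=A(S^{1/p})$ and
\[ A^\perf=\colim(A\to A^\flat\to A^{\flat\flat}\to\cdots). \]
If $e=1$, put $A^\perf=A$. The functor $(-)^\perf$ preserves colimits, finite
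products and $\A^1$-homotopies. The next result is an effective analogue of a
theorem of Elmanto--Khan \cite{EK}.

\begin{prop}\label{prop:frob}
For every pointed sheaf $A$, the map $F(A)\to F(A^\perf)$ is an equivalence.
\end{prop}
\begin{proof}
For $Y$ smooth, $Y\to Y^\flat$ is the Frobenius of a smooth scheme. So it
suffices to show that $M\to M^\flat$ is an equivalence for $M\in\cC$. Passing
to homotopy sheaves, we may take $M$ to be a strictly homotopy invariant sheaf
of $\ZZ[1/p]$-modules with transfers. The cokernel $N$ of $M\to M^\flat$ is
another such sheaf, and $N\to N^\flat$ is zero. It is therefore enough to prove
that $M\to M^\flat$ is always injective.

Let $m\in M(Y)$ be in the kernel. We may assume that $Y$ is affine with étale
coordinates $y_1,\dots,y_r$. Define a finite cover $C\to Y\times\A^1_t$ by
\[ x_i^p-t^{p-1}x_i=y_i\qquad(1\le i\le r). \]
The map $(x,t):C\to\A^{r+1}$ is étale. The fibre $C_0\to Y$ over $t=0$ is the
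Frobenius, so $m|_{C_0}=0$. Over $t\neq0$ the cover is a product of
Artin--Schreier covers, hence $\A^1$-homotopic to a split cover. There the
transfer of $m|_C$ is thus $p^rm$.

Let $D$ be the henselisation of $Y\times\A^2_{t,s}$ along $t=0$, and put
$D'=C\times_{Y\times\A^1}D$. This is henselian along $C_0\times\A^1_s$. Hence
$(x,st):D'\to\A^{r+1}$ lifts uniquely to a map $\rho:D'\to C$ extending the
projection $C_0\times\A^1\to C_0$. For $s=1$ the map $\rho$ is the projection,
and for $s=0$ it lands in $C_0$. So the element
\[ n=tr(\rho^*(m|_C))\in M(D[1/t]) \]
restricts to $0$ at $s=0$ and to $p^rm$ at $s=1$.

The boundary of $n$ lies in $H^1_{t=0}(D,M)=M_{-1}(Y\times\A^1_s)$. It is
independent of $s$ and vanishes at $s=0$, so $n$ extends to $D$. By
unramifiedness the extension still restricts to $0$ and $p^rm$ at $s=0$ and
$s=1$. Its restriction to $t=0$ lies in $M(Y\times\A^1_s)=M(Y)$. Hence
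$p^rm=0$, and $m=0$.
\end{proof}

\section{The sheaves $G_n$}\label{sec:G}

For $Y$ smooth, define
\[ G_n(Y)=\Omega^n_\PP\,h(T^n\wedge Y_+)\in\cS,\qquad
 Fr_n(Y)=\Omega^n_\PP(T^n\wedge Y_+). \]
The loops are taken in sheaves, without $\A^1$-localisation. By Lemma
\ref{lemm:germs}, an $S$-point of $G_n(Y)$ is a triple $(Z,\phi,g)$. Here $Z$
is a finite $S$-scheme with an unramified map $\pi:Z\to\A^n_S$, and $\phi$ and
$g$ are germs along $Z$ of maps to $\A^n$ and $Y$, with $\phi$ cutting out $Z$.
In particular $Z$ is flat over $S$. The subsheaf $Fr_n(Y)$, where $\pi$ is a
closed immersion, is Voevodsky's sheaf of framed correspondences.

The collapse $\PP\to T$ induces stabilisation maps $G_n(Y)\to G_{n+1}(Y)$, given
by $\phi\mapsto(\phi,x_{n+1})$. We write $G_\infty(Y)$ and $Fr_\infty(Y)$ for
the colimits. There are canonical maps
$\lambda G_n(Y)\to\Omega^n_\PP(T^n\otimes F(Y_+))$, compatible with
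stabilisation.

\begin{prop}\label{prop:Q}
The map $\lambda G_\infty(Y)\to QF(Y_+)$ is an equivalence.
\end{prop}
\begin{proof}
\emph{Step 1. The map $Fr_\infty(Y)\to G_\infty(Y)$ becomes an equivalence in
$\SH^{S^1}(k)$.} We omit $Y$ from the notation. Let $\tilde G_{n,m}$ classify a
point of $G_n$ together with a germ $\varepsilon$ of a map to $\A^m$ such that
$(\pi,\varepsilon):Z\to\A^{n+m}_S$ is a closed immersion. Appending zeros, form
$\tilde G_n=\colim_m\tilde G_{n,m}$.

The projection $\tilde G_n\to G_n$ is a motivic equivalence. By universality of
colimits it suffices to show that its fibre over an $S$-point is motivically
contractible over $S$. Locally on $S$ the fibre has a section $\varepsilon_0$.
The homotopies $(\varepsilon,t\varepsilon_0)$ and
$((1-t)\varepsilon,\varepsilon_0)$ then contract each stage of the fibre inside
a later one.

Define $j_t:\tilde G_{n,m}\to G_{n+m}$ by mapping $Z$ to $\A^{n+m}_S$ via
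$(\pi,t\varepsilon)$, and using the germs $(\phi(x),y-t\varepsilon(x))$ and
$g(x)$. Here $(x,y)$ are the coordinates on $\A^n\times\A^m$. This is
compatible with increasing $m$. The map $j_0$ is the stabilisation, $j_1$ lands
in $Fr_{n+m}$, and $j_1$ is the identity on $\tilde G_{n,0}=Fr_n$.

After applying $\Sigma^\infty_{S^1,+}$ we thus have maps
$Fr_n\to G_n\to Fr_\infty\to G_\infty$ in $\SH^{S^1}(k)$, in which both twofold
composites are the canonical maps. Homotopy sheaves commute with filtered
colimits, so the claim follows.

\emph{Step 2.} For a functor $\Phi$ from smooth schemes to pointed sheaves with
$\Phi(\emptyset)=*$, put
\[ M_\Phi(Y)=\colim_m\Sigma^{-m}\Sigma^\infty_{S^1}|\Phi(S^m\otimes Y)|
 \in\SH^{S^1}(k)[1/e], \]
where $S^m\otimes Y$ is the simplicial scheme with one copy of $Y$ for each
non-base simplex of $S^m$. By Step 1,
$M_{Fr_\infty}(Y)\simeq M_{G_\infty}(Y)$. Since $G_\infty$ takes sums to
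products, $M_{G_\infty}(Y)$ is the spectrum underlying $\lambda G_\infty(Y)$.
The composite
\[ M_{Fr_\infty}(Y)\to M_{G_\infty}(Y)\to QF(Y_+) \]
is induced by the unit maps $T^n\wedge Y_+\to h(T^n\wedge Y_+)$. It is
therefore the canonical map of (R3), followed by the equivalence given by (R2).
So the second map is an equivalence too.
\end{proof}

\begin{rmk}\label{rmk:usual}
For a finite étale $S'\to S$ with an embedding $S'\subset\A^m_S$, the homotopy
$j_t$ with $n=0$ joins the span $S\leftarrow S'=S'$ to the Pontryagin--Thom
collapse of the embedding. So the transfers that (R2) puts on a motivic
spectrum are the usual ones.
\end{rmk}

\section{The multiplicity filtration}\label{sec:mult}

Fix $n\ge1$. We omit $Y$ from the notation when $Y=Spec(k)$.

\subsection{The subquotients}

The \emph{multiplicities} of a finite $S$-scheme $Z$ are the lengths of the
local rings of its geometric fibres. We call $Z$ \emph{punctual} at $s\in S$ if
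its geometric fibre over $s$ has exactly one point; this is a closed condition
on $s$. Let $G_n^{\le d}(Y)\subset G_n(Y)$ be the subobject where all
multiplicities are at most $d$. These form an exhaustive filtration in $\cS$,
with $G_n^{\le0}(Y)=0$.

Let $X_d(Y)\subset Fr_n(Y)$ be the subsheaf where $Z$ has degree $d$. Let
$X'_d(Y)\subset X_d(Y)$ be the subsheaf where $Z$ is nowhere punctual, and put
$A_d(Y)=X_d(Y)/X_d'(Y)$. The stalk of $A_d(Y)$ consists of the base point and
the triples that are punctual at the closed point.

\begin{lemm}\label{lemm:gr}
For $d\ge1$ the inclusions induce an equivalence
$h(A_d(Y))\simeq G_n^{\le d}(Y)/G_n^{\le d-1}(Y)$ in $\cS$.
\end{lemm}
\begin{proof}
Let $S$ be henselian local. Then $G_n^{\le d}(Y)(S)$ is the free
$E_\infty$-monoid on the groupoid of triples with $Z$ connected. So the stalk
of the cofibre is free on those connected triples whose multiplicity in the
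closed fibre is exactly $d$.

For such a triple, take the separable closure of the residue field of $S$ in
that of $Z$. It gives a unique factorisation $Z\to S'\to S$ with $S'$ connected
and finite étale over $S$, and $Z$ punctual at the closed point of $S'$. Then
$Z$ has degree $d$ over $S'$. The map $Z\to\A^n_{S'}$ is unramified, and
radicial on the closed fibre, so it is a closed immersion by Nakayama's lemma.
Germs along $Z$ on $\A^n_{S'}$ and on $\A^n_S$ are the same. The generators
thus form the groupoid of pairs $(S',a)$ with $S'$ connected and
$*\ne a\in A_d(Y)(S')$. These are the generators of $h(A_d(Y))(S)$.
\end{proof}

We need to locate the point of a punctual fibre. Write $d=qm$, with $q$ a power
of $e$ and $m$ invertible in $k$. Let $\chi_i$ be the coefficient of $X^{d-q}$
in the characteristic polynomial of $x_i$ on $\cO_Z$. Define the \emph{centre}
\[ c:X_d(Y)^\perf\to(\A^n)^\perf,\qquad c_i=(-\chi_i/m)^{1/q}. \]
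If a geometric fibre of $Z$ is concentrated at $v$, the characteristic
polynomial there is $(X^q-v_i^q)^m$, so $c=v$ at that point. In characteristic
zero $c$ is the barycentre. Its construction is the only reason for inverting
$e$.

\subsection{The projection formula}

Let $J(Y)$ be the sheaf of germs, along the zero section of $\A^n_S$, of maps
to $Y$. The inclusion $Y\to J(Y)$ of constant germs is an $\A^1$-homotopy
equivalence, by the homotopy $g(tx)$.

\begin{prop}\label{prop:proj}
The canonical map $\lambda G_n\otimes F(Y_+)\to\lambda G_n(Y)$ is an
equivalence.
\end{prop}
\begin{proof}
The map is given by taking $g$ constant, so it respects the filtrations. By
Lemma \ref{lemm:gr} and Proposition \ref{prop:frob}, it suffices to show that
$A_d\wedge Y_+\to A_d(Y)$ becomes a motivic equivalence after perfection.

Work with perfections throughout. Consider the sheaf of triples $(Z,\phi,g)$
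with $(Z,\phi)\in X_d$ and $g$ a germ along the union of $Z$ and the section
$c(Z)$. It maps to $X_d(Y)$ by restriction. It also maps to $X_d\times J(Y)$,
by taking $g(c(Z)+x)$. Over a henselian local base with $Z$ punctual at the
closed point, the schemes $Z$, $c(Z)$ and their union are local with the same
closed point, so the three kinds of germs agree. Dividing by the nowhere
punctual triples, we obtain an isomorphism $A_d(Y)\cong A_d\wedge J(Y)_+$. It
is compatible with constant germs, and the claim follows.
\end{proof}

\subsection{Effectivity}

Let $C_n\in\cC$ be the cofibre of the unit map $\tunit\to\lambda G_n$, which is
given by the point $(Z,\phi)=(0,x)$. Let $\cC(r)\subset\cC$ be the localising
subcategory generated by the objects $T^r\otimes M$. If $H'$ is dense and open
in a smooth scheme $H$, then $F(H/H')\in\cC(1)$. This follows from homotopy
purity, on stratifying the complement by smooth schemes with trivial normal
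bundle. The use of density below follows Bachmann--Elmanto \cite{BE}.

\begin{prop}\label{prop:eff}
We have $C_n\in\cC(1)$.
\end{prop}
\begin{proof}
Let $H_d$ be the scheme of local complete intersections $Z\subset\A^n$ of
degree $d$ with a basis of the conormal module. It is smooth
\cite[\S5.1]{EHKSY}. Let $H_d'$ be the open subscheme where $Z$ is not
punctual. Over an affine base a basis lifts to polynomials, any lift to germs
cuts out $Z$, and any two lifts are joined by a linear homotopy. So the fibres
of $X_d\to H_d$ are contractible, and $F(A_d)\simeq F(H_d/H'_d)$.

For $d=1$ we have $H_1=\A^n\times GL_n$ and $H'_1=\emptyset$. The cofibre of
$\tunit\to F(A_1)$ is thus $\Sigma^{-1}F(\A^{n^2}/GL_n)$, which lies in
$\cC(1)$.

For $d\ge2$ it suffices to show that $H'_d$ is dense. Take a geometric point of
the complement. We may assume that $Z$ is concentrated at the origin, with
basis given by polynomials $\phi$. Over a power series ring in $t$, the
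component through the origin of the zero scheme of $\phi+tx$ is a deformation
of this point of $H_d$. Its generic fibre contains the origin as a reduced
point, since $\det(d\phi(0)+t)\ne0$. As $d\geq2$, that fibre is not punctual.
We conclude by Lemma \ref{lemm:gr}.
\end{proof}

\subsection{Scanning}

Let $V_d\subset J(\A^n)$ be the subsheaf of germs $\phi$ such that
$\dim_\kappa\kappa[[x]]/(\phi)\le d$ at every point $Spec(\kappa)$ of the base.
In that case $(\phi)\supset(x)^d$, so this is an open condition on the $d$-jet
of $\phi$. The sheaf $V_0$ is the preimage of $\A^n\setminus0$ under
$\epsilon:\phi\mapsto\phi(0)$. Put $V_\infty=\bigcup_dV_d$.

\begin{prop}\label{prop:scan}
We have $T^n\otimes C_n=0$.
\end{prop}
\begin{proof}
The composite
\[ F(\PP^{\wedge n})\to\PP^{\wedge n}\otimes\lambda G_n\to F(T^n) \]
of the unit map and evaluation is the collapse map. So it suffices to show that
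evaluation is an equivalence.

\emph{Step 1. The map $\epsilon:V_\infty/V_0\to T^n$ is a motivic equivalence.}
A linear homotopy shows that $V_0\to\A^n\setminus0$ is one, so we must show
that $V_\infty$ is contractible. Put $d'=(d+1)^n$. If $P$ is an $n$-tuple of
polynomials of degree at most $d$, then $P+(x_1^{d+1},\dots,x_n^{d+1})$ has a
finite zero scheme of degree $d'$, so lies in $V_{d'}$. A germ $\phi\in V_d$ is
joined within $V_d$, by a linear homotopy, to this tuple with $P$ its $d$-jet.
Hence $V_d\to V_{d'}$ factors up to homotopy through an affine space, and the
colimit is contractible.

\emph{Step 2. Evaluation lifts to a filtered map.} Let
$(Z,\phi)\in G_n^{\le d}(S)$, with $\phi$ locally defined on an étale
$\A^n_S$-scheme $U$. Translations of $\A^n$ lift to germs on $U$. So
$u\mapsto\phi(u+x)$ is a map $\tilde\phi:U\to J(\A^n)$ with
$\epsilon\tilde\phi=\phi$. The multiplicity of $\tilde\phi(u)$ is that of $Z$
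at $u$, or zero if $u\notin Z$. Hence $\tilde\phi$ lands in $V_d$. By Lemma
\ref{lemm:germs}, the rule $(Z,\phi)\mapsto(Z,\tilde\phi)$ defines maps
\[ G_n^{\le d}\to\Omega^n_\PP\,h(V_d/V_0) \]
in $\cS$, compatible in $d$. Their adjoints give maps
$\PP^{\wedge n}\otimes\lambda G_n^{\le d}\to F(V_d/V_0)$, whose colimit lifts
evaluation along $\epsilon$. By Step 1 it remains to show that these are
equivalences on subquotients.

\emph{Step 3. The subquotients.} The construction of Step 2 sends $X_d$ into
$\Omega^n_\PP(V_d/V_0)$ and $X'_d$ into $\Omega^n_\PP(V_{d-1}/V_0)$. By Lemma
\ref{lemm:gr}, the map on subquotients is therefore obtained by applying $F$ to
\[ \PP^{\wedge n}\wedge A_d\to V_d/V_{d-1},\qquad
 (v,Z,\phi)\mapsto\phi(v+x). \]
Let $N$ be the quotient of $(\PP^1)^n\times X_d$ by the subsheaf where no
geometric fibre of $Z$ is concentrated at $v$. Our map factors as
\[ \PP^{\wedge n}\wedge A_d\xrightarrow{\ \alpha\ }N
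 \xrightarrow{\ \beta\ }V_d/V_{d-1}, \]
where $\alpha$ is the quotient map.

Let $S$ be henselian local. A non-base element of $(V_d/V_{d-1})(S)$ is a tuple
of functions on the henselisation of $\A^n_S$ at the origin of the closed
fibre, of multiplicity exactly $d$. Its zero scheme is finite of degree $d$
over $S$ and closed in $\A^n_S$. So it is the same as an element of $X_d(S)$
whose closed fibre is concentrated at the origin. Translating by $v$, we see
that $(v,\beta):N\to\A^n_+\wedge V_d/V_{d-1}$ is bijective on stalks. Hence
$\beta$ is a motivic equivalence.

For $\alpha$ we pass to perfections. A fibre of $Z$ is concentrated at $v$ if
and only if it is punctual and $v=c(Z)$ there. The automorphism
$(v,Z,\phi)\mapsto(v-c(Z),Z,\phi)$ preserves the points at infinity. It
therefore identifies $\alpha^\perf$ with the perfection of the collapse map
$\PP^{\wedge n}\wedge A_d\to T^n\wedge A_d$. By Proposition \ref{prop:frob},
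$F(\alpha)$ is an equivalence.
\end{proof}

\section{Cancellation}\label{sec:canc}

\begin{thm}\label{thm:rec}
Let $k$ be a perfect field of exponential characteristic $e$. Then $\sigma$
induces a symmetric monoidal equivalence
\[ \SH^{S^1,\fet}(k)[1/e]\simeq\SH(k)^{\mathrm{eff}}[1/e]. \]
\end{thm}
\begin{proof}
The functor $\sigma$ preserves colimits and sends $F(Y_+)$ to
$\Sigma^\infty_+Y$. So it suffices to show that $M\to QM$ is an equivalence for
all $M\in\cC$. By Propositions \ref{prop:Q} and \ref{prop:proj}, the canonical
map $Q\tunit\otimes M\to QM$ is an equivalence for $M=F(Y_+)$, hence for all
$M$. It remains to show that the cofibre $C$ of $\tunit\to Q\tunit$ is zero. By
Proposition \ref{prop:Q} we have $C=\colim_nC_n$.

Proposition \ref{prop:scan} gives $QC_n=0$. Hence $Q\tunit\otimes C\simeq QC=0$.
Tensoring the cofibre sequence $\tunit\to Q\tunit\to C$ with $C$, we obtain
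\[ C\otimes C\simeq\Sigma C. \]
By Proposition \ref{prop:eff}, $C\in\cC(1)$. Thus
$C\simeq\Sigma^{1-n}C^{\otimes n}$ lies in $\cC(n)$ for every $n$. Using
Proposition \ref{prop:scan} again, we get $C\otimes C_n=0$ for every $n$.
Therefore $\Sigma C\simeq C\otimes C=\colim_nC\otimes C_n=0$.
\end{proof}

The unit of $\cS$ is the stack $\coprod_mB_\et\Sigma_m$ of finite étale
schemes. We thus obtain a motivic Barratt--Priddy--Quillen theorem.

\begin{corr}
In characteristic zero, the motivic $S^1$-spectrum obtained by group completing
$\coprod_mB_\et\Sigma_m$ is the $S^1$-spectrum underlying the motivic sphere
spectrum.
\end{corr}

\section{The sheaf $\ul\pi_0(E)^\times$}\label{sec:units}

Nothing is inverted in this section. Let $E$ be a normed spectrum over smooth
$k$-schemes \cite[Definition 7.1]{BH}. It is a section of $\SH^\otimes$ over
the category of spans, and the unit is a cocartesian section. So
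$X\mapsto Map_{\SH(X)}(\tunit,E_X)$ is an object of $\cS$, whose monoid
structure is multiplication and whose transfers are the norms. The invertible
components form a grouplike object $GL_1(E)\in\cS$.

Put $R_*=\ul\pi_0(E)_*$ and $R=R_0$. The sheaf of components of $GL_1(E)$ is
$R^\times$, and its higher homotopy sheaves are those of $\Omega^\infty E$.

\begin{lemm}\label{lemm:H1}
For every finitely generated field extension $K/k$ we have
$H^1(\A^1_K,R^\times)=0$.
\end{lemm}
\begin{proof}
\emph{Step 1. Specialisation.} Let $\cO$, $L$, $\kappa$ and $f$ be as in (R4).
Every $x\in R(L)$ can be written as $a+[f]b$ with $a\in R(\cO)$ and
$b\in R_{-1}(\cO)$. Put
\[ \theta(x)=\bar a+[\tau]\bar b\in R(\kappa[\tau^{\pm1}]),\qquad
 s^f(x)=\bar a\in R(\kappa). \]
These are well defined, because $\bar b=\partial^f(x)$ and
$\lra{-1}\bar a=\partial^f([-f]x)$. They are ring homomorphisms, because $[f]$
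and $[\tau]$ satisfy the same commutation rule and the same relation
$[u]^2=[-1][u]$. Moreover $x\in R(\cO)$ if and only if $\theta(x)\in R(\kappa)$.

\emph{Step 2. Reduction to a purely inseparable point.} For a closed point
$z\in\A^1_K$, let $\cO$ be the henselian local ring at $z$. An
$R^\times$-torsor is trivial away from finitely many such points, and the
cohomology with support in $z$ is $R(L)^\times/R(\cO)^\times$. So it suffices
to show that, for each $z$, the map
\[ R(\A^1_K\setminus z)^\times\to R(L)^\times/R(\cO)^\times \]
is surjective.

Let $K'$ be the separable closure of $K$ in $\kappa$, and let $z'\in\A^1_{K'}$
be the canonical point over $z$. It has the same henselisation as $z$. Over
$\cO$, the cover $\A^1_{K'}\to\A^1_K$ is the sum of a trivial sheet through
$z'$ and a cover avoiding $z'$. Hence a unit on $\A^1_{K'}\setminus z'$ and its
norm have the same class in $R(L)^\times/R(\cO)^\times$. We may thus assume
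$K'=K$. Then $z$ is defined by $f=t^q-\zeta^q$, where $\kappa=K(\zeta)$ and $q$
is a power of $e$.

\emph{Step 3. Surjectivity.} Put $B=R(\A^1_K\setminus z)$. Specialisation at
infinity, with uniformiser $1/t$, is a ring retraction $s^\infty:B\to R(K)$.
Let $B_0$ be its kernel. Since $R(\A^1_K)=R(K)$ and $H^1(\A^1_K,R)=0$, the map
$\partial^f:B_0\to R_{-1}(\kappa)$ is bijective.

We claim that $s^f(B_0)=0$. Let $x\in B$, and write its base change to $\kappa$
as $x_\kappa=a+[t-\zeta]b$ with $a,b$ constant. Over $\kappa$ we have
$f=(t-\zeta)^q$, so $[f]$ is a multiple of $[t-\zeta]$. Therefore
$s^f(x)=s^{t-\zeta}(x_\kappa)=a$. On the other hand $t-\zeta=t(1-\zeta/t)$
gives $s^\infty([t-\zeta]b)=0$. So $a=s^\infty(x)_\kappa$, which proves the
claim.

Thus $\theta$ restricts to a multiplicative bijection
$1+B_0\to1+[\tau]R_{-1}(\kappa)$. For $u\in R(L)^\times$, both
$\theta(u)/s^f(u)$ and its inverse lie in the target. So this element is
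$\theta(v)$ for some $v\in B^\times$. Then $\theta(u/v)\in R(\kappa)^\times$,
and $u/v\in R(\cO)^\times$ by Step 1.
\end{proof}

\begin{thm}\label{thm:strict}
For every normed spectrum $E$ over a perfect field, the sheaf
$\ul\pi_0(E)^\times$ is strictly homotopy invariant.
\end{thm}
\begin{proof}
By (R1) it suffices to show that the Nisnevich classifying space $BGL_1(E)$ is
$\A^1$-invariant. Its value on $X$ is the space of $E$-modules in $\SH(X)$ that
are locally equivalent to $E_X$. Let $\pi:\A^1_X\to X$ be the projection. Since
$\pi^*$ is fully faithful, we need only show that each locally trivial module
$\mathcal L$ on $\A^1_X$ is pulled back from the zero section.

For this it suffices that the unit $\mathcal L\to\pi^*\pi_\sharp\mathcal L$ be
an equivalence. The unit commutes with base change in $X$, and pullbacks to
points are jointly conservative \cite[Proposition B.3]{BH}. So we may assume
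$X=Spec(K)$. As $\A^1_K$ has Nisnevich homotopy dimension one, $\mathcal L$ is
classified by an element of $H^1(\A^1_K,R^\times)$. It is trivial by Lemma
\ref{lemm:H1}.
\end{proof}

\section{Delooping $GL_1(E)$}\label{sec:deloop}

Let $g(E)$ be the connective sheaf of spectra with transfers corresponding to
$GL_1(E)$. We write $GL_1(E)[1/e]$ for $\Omega^\infty(g(E)[1/e])$. In
characteristic zero this is $GL_1(E)$ itself.

\begin{thm}\label{thm:final}
Let $k$ be a perfect field of exponential characteristic $e$, and let $E$ be a
normed spectrum over $k$. There is a very effective spectrum
$gl_1(E)\in\SH(k)[1/e]$, functorial in $E$, with an equivalence
\[ \Omega^\infty gl_1(E)\simeq GL_1(E)[1/e] \]
of sheaves with transfers. This characterises $gl_1(E)$ uniquely. In particular
$\ul\pi_0(E)^\times[1/e]$ is the zeroth sheaf of a homotopy module whose finite
étale transfers are the norms of $E$.
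\end{thm}
\begin{proof}
By Theorem \ref{thm:strict} and (R1), all homotopy sheaves of $g(E)$ are
strictly homotopy invariant. So $g(E)\in\SH^{S^1,\fet}(k)$, and
$g(E)[1/e]=\lambda GL_1(E)$. Put $gl_1(E)=\sigma\lambda GL_1(E)$. This is very
effective, since every object of $\cS$ is a colimit of representables. By
Theorem \ref{thm:rec} its underlying object of $\cC$ is $g(E)[1/e]$.

Any very effective spectrum corresponds to a connective object of $\cC$, and
such an object is determined by its zeroth space in $\cS$. This gives
uniqueness. For the last statement take $\ul\pi_0(gl_1(E))_*$ and use Remark
\ref{rmk:usual}.
\end{proof}

\begin{corr}\label{corr:GW}
Over every perfect field, $\ul{GW}^\times$ is the zeroth sheaf of a homotopy
module whose finite étale transfers are the norms of the sphere spectrum. In
characteristic $2$ one may take
$\ul k^M_*\oplus\ul k^M_{*+1}\oplus\ul I^{*+2}$, where $\ul k^M_*=\ul K^M_*/2$.
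\end{corr}
\begin{proof}
If $char(k)\ne2$, then $\ul{GW}^\times$ is $2$-primary torsion by the
presentation in \cite[\S7]{B1}, so Theorem \ref{thm:final} applies. The norms
are those of Rost \cite[\S10]{BH}, and this is the case proved in \cite{B1}.

Let $char(k)=2$, and put $\pf a=\lra a-1$. Then $2\ul I=0$ and $\pf a^2=0$.
Moreover $[a][b]\mapsto\pf a\pf b$ identifies $\ul K_2^{MW}/2$ with $\ul I^2$
\cite[\S3]{Ca}. By Theorem \ref{thm:strict} and (R1), the map
$(a,b)\mapsto1+\pf a\pf b$ extends to a homomorphism
$\ul K_2^{MW}\to\ul{GW}^\times$. Its values have square $1$, so it induces
$\exp:\ul I^2\to\ul{GW}^\times$. For a field $K$, the group $I(K)$ is generated
by the elements $\pf a$. Since $\pf c^2=0$, it follows that
\begin{equation}\label{eq:exp}
 \exp(x\pf c)=1+x\pf c\qquad(x\in I(K),\ c\in K^\times).
\end{equation}
Hence for $n\ge2$ the map $\exp$ sends $I^n$ to $1+I^n$, and induces the
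identity of $I^n/I^{n+1}$. For $K$ finitely generated over $k$ we have
$I^n(K)=0$ for large $n$ \cite{Mi}. Since $I/I^2=K^\times/2$, the map
\[ \ZZ/2\oplus\Gm/2\oplus\ul I^2\to\ul{GW}^\times,\qquad
 (n,a,x)\mapsto(-1)^n\lra a\exp(x) \]
is bijective on fields. It is thus an isomorphism, both sides being strictly
homotopy invariant.

It remains to compare transfers with norms over fields. As in \cite[\S4]{B1},
an injective base change of odd degree reduces this to a separable quadratic
extension $A/K$. This is an Artin--Schreier extension, hence $\A^1$-homotopic
to the split one, so $N(y|_A)=y^2$ for $y\in GW(K)$. In particular $N(-1)=1$,
as required for the first summand. For the second, $N\lra a=\lra{N_{A/K}a}$,
because the norm of the automorphism $a$ of $T$ is induced by the $K$-linear
automorphism $a$ of $A$.

By Bass--Tate \cite{BT} we have $K_n^M(A)=K_1^M(A)K^M_{n-1}(K)$. Together with
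the finiteness of the filtration, this shows that $I^2(A)$ is generated by the
elements $w=x\pf c$ with $x\in I(A)$ and $c\in K^\times$. For these,
$N(w)=N(x)\pf c^2=0$. The distributive law for norms \cite[\S7.2]{BH} and
\eqref{eq:exp} now give
\[ N(\exp w)=1+tr(w)+N(w)=1+tr(x)\pf c=\exp(tr(w)).\qedhere \]
\end{proof}

\section{A counterexample in positive characteristic}\label{sec:counter}

\begin{thm}\label{thm:counter}
Let $k$ be perfect of characteristic $p>0$, and let $E$ be the free normed
spectrum on $T$. Then the presheaf of groups $X\mapsto E^{0,0}(X)^\times$ is
not of the form $X\mapsto M^{0,0}(X)$ for any $M\in\SH(k)$. Consequently
Theorems \ref{thm:rec} and \ref{thm:final} are false without inverting $p$.
\end{thm}
\begin{proof}
The last sentence follows from the first claim, since
$g(E)\in\SH^{S^1,\fet}(k)$. We shall use the operation $P^1$ of Primozic
\cite{Pr}. It is a map $H\mathbb F_p\to\Sigma^{2p-2,p-1}H\mathbb F_p$ of
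motivic spectra, which on $CH^*/p$ is a derivation and on $CH^1/p$ is the
$p$-th power.

\emph{Step 1. The spectrum $E$.} We have $E=\bigvee_mD_m$, where $D_m$ is the
Thom spectrum of the permutation representation over $B_\et\Sigma_m$; see
\cite[\S16.4]{BH} and \cite{BEH}. Let $x\in E^{0,0}(\PP^1)$ be the class of
$\PP^1\to T=D_1$. It vanishes on both standard affine lines, so $x^2=0$ and
$1+x$ is a unit.

In characteristic $p$, the regular representation of $\ZZ/p$ is an iterated
extension of trivial ones. So its Thom spectrum is
$T^p\wedge(B_\et\ZZ/p)_+$. Using the transfer along
$B_\et\ZZ/p\to B_\et\Sigma_p$, formed on geometric approximations, we get a map
\[ r:E\to D_p\to T^p\wedge(B_\et\ZZ/p)_+\to T^p. \]
Its restriction along the product map $T^{\wedge p}\to D_p$ is a sum of
$(p-1)!$ automorphisms, each of rank one.

\emph{Step 2. A framed cover.} Let $B$ be the complement of the zero section in
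$\cO(p)$ over $\PP^{2p}$. Let $L$ be the pullback of $\cO(1)$, and put
$v=c_1(L)$. Then $L^p$ is trivialised and $CH^*(B)=\ZZ[v]/(pv,v^{2p+1})$. Let
$\cB\to B$ be the vector bundle of polynomials
\[ f=\xi^p+b_1\xi^{p-1}+\dots+b_{p-1}\xi+1,\qquad b_i\in L^i, \]
where $\xi$ is the coordinate on the total space of $L$. Let $\pi:Z\to\cB$ be
the zero scheme of $f$. It is finite flat of degree $p$, with
$\pi_*\cO_Z=\bigoplus_{i=0}^{p-1}L^{-i}$. On $Z$ the section $\xi$ is
invertible. So $Z$ is smooth over $k$, and the cotangent complex
$[L^{-p}\to L^{-1}]$ of $\pi$ is trivialised in $K$-theory. That is, $\pi$ is
framed.

Let $W$ be the Weil restriction of $\PP^1$ along $\pi$. This smooth scheme
classifies pairs $(f,\varphi:Z\to\PP^1)$.

\emph{Step 3. The group $CH^p(W)$.} Stratify $W$ by the subschemes $W_j$ where
$\varphi^{-1}(0)$ is flat of degree $j$. Then $W_0$ is a vector bundle over
$\cB$, and $W_p\cong\cB$ has codimension $p$.

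Let $0<j<p$, and let $\cB_j$ be the scheme of factorisations $f=f_1f_2$ into
monic polynomials with $\deg f_1=j$. It has the same dimension as $\cB$. The
constant terms of $f_1$ and $f_2$ are mutually inverse, so $\cB_j$ is a vector
bundle over the $\Gm$-torsor of $L^j$. Hence
$CH^*(\cB_j)=CH^*(B)/(jv)=\ZZ$.

Over a local base $\cO_Z$ is semilocal. So a map $\varphi$ with
$\varphi^{-1}(0)=\{f_1=0\}$ can be written as $[f_1:g]$. The element $g$ is
unique up to multiplication by a unit congruent to $1$ modulo $f_2$. It follows
that $\varphi\mapsto g\bmod f_2$ identifies $W_j$ with the open subscheme,
given by $(f_1,f_2,g)=(1)$, of a vector bundle of rank $p-j$ over $\cB_j$. Thus
$W_j$ has codimension $j$ and $CH^{p-j}(W_j)=0$. By localisation, $CH^p(W)$ is
generated by $v^p$ and $[W_p]$.

\emph{Step 4. The contradiction.} Suppose that $M$ exists. Then the groups
$E^{0,0}(-)^\times$ have framed transfers, compatible with base change
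\cite{EHKSY}. Let $y\in E^{0,0}(W)^\times$ be the transfer of
$\varphi^*(1+x)$ along $Z\times_\cB W\to W$. The map
$ry:\Sigma^\infty_+W\to T^p$ gives a class
\[ \gamma=av^p+b[W_p]\in CH^p(W)/p. \]
Since $\gamma$ is pulled back from $T^p$ and $H^{2p-2,p-1}(k,\mathbb F_p)=0$,
we have $P^1\gamma=0$.

Choose a point of $\cB$, over a finite extension of $k$, at which $Z$ is split
étale. Enlarge the field so that the units describing the framing are squares.
The fibre of $W$ is $(\PP^1)^p$, and $y$ restricts to $\prod_i(1+x_i)$. By Step
1, $\gamma$ restricts to $(p-1)!$ times the class of a point. So
$b=(p-1)!\ne0$ in $\mathbb F_p$.

Now restrict $\gamma$ to the constant maps $\PP^1\times\cB\subset W$, and let
$w\in CH^1(\PP^1)$ be the class of a point. The preimage of $W_p$ is
$0\times\cB$, with excess bundle $\pi_*\cO_Z/\cO$. So $[W_p]$ restricts to
$\pm(p-1)!\,wv^{p-1}$. But in the ring $\mathbb F_p[w,v]/(w^2,v^{2p+1})$ we
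have
\[ P^1(v^p)=0,\qquad P^1(wv^{p-1})=-wv^{2p-2}\ne0. \]
Hence $P^1\gamma\ne0$, a contradiction.
\end{proof}

\appendix
\section{Recollections on motivic spectra}\label{sec:app}

Throughout, $k$ is perfect. None of the following is new.

\paragraph{(R1) Strict homotopy invariance \cite{Mo1,Mo2}.}
A sheaf of spectra is $\A^1$-invariant if and only if its homotopy sheaves are
strictly homotopy invariant. Such sheaves are unramified, and they are closed
under kernels and cokernels. If the sheaf $\ul\pi_1$ of an $\A^1$-invariant
sheaf of spaces is abelian, it is strictly homotopy invariant. Every pointed
map from $\Gm^{\wedge2}$ to a strictly homotopy invariant sheaf extends
uniquely to a homomorphism on $\ul K_2^{MW}$ \cite[Theorem 3.37]{Mo2}.

\paragraph{(R2) Transfers after inverting $T$.}
The canonical functor $\SH(k)\to\SH^{S^1,\fet}(k)[T^{-1}]$ is an equivalence.
This is \cite[Theorem 1.1]{B2} for the trivial group.

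\paragraph{(R3) Framed motives.}
For $Y$ smooth, the canonical map from the $S^1$-spectrum
$(|Fr_\infty(S^m\otimes Y)|)_m$ to the $S^1$-spectrum underlying
$\Sigma^\infty_\PP Y_+$ is an equivalence in $\SH^{S^1}(k)$. For infinite $k$
this is the theorem of Garkusha--Panin \cite[\S\S10--11]{GP}, completed in
characteristic $2$ by \cite{DP}.

The case of finite $k$ follows by base change to $k(t^{1/p^\infty})$. This
essentially smooth base change commutes with both sides \cite[Appendix A]{Ho}.
It is conservative, because $M(K)\to M(K(t^{1/p^r}))$ is injective for every
strictly homotopy invariant sheaf $M$ and every finitely generated $K/k$.

\paragraph{(R4) Residues \cite[Appendix A]{B1}.}
Let $M_*$ be a homotopy module. Let $\cO$ be an essentially smooth henselian
discrete valuation ring with fraction field $L$, residue field $\kappa$ and
uniformiser $f$. The restriction $M_*(\cO)\to M_*(\kappa)$, written
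$b\mapsto\bar b$, is surjective. The residue
$\partial^f:M_*(L)\to M_{*-1}(\kappa)$ has kernel $M_*(\cO)$. It satisfies
$\partial^f([uf]b)=\lra{\bar u}\bar b$ for $u\in\cO^\times$ and
$b\in M_*(\cO)$. Finally,
$M_*(\kappa[\tau^{\pm1}])=M_*(\kappa)\oplus[\tau]M_{*-1}(\kappa)$.

\end{document}
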